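\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\HH}{{\rm HH}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Sn}{{\mathfrak S}_n}
\newcommand{\wH}{\widetilde H}
\newcommand{\ka}{{\mathcal A}}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\km}{{\mathcal M}}
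\newcommand{\ko}{{\mathcal O}}
\newcommand{\ku}{{\mathcal U}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\kz}{{\mathcal Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\renewcommand{\cong}{\simeq}

\begin{document}

\title[Hilbert powers of Kuznetsov components]{Hyperk\"ahler models for Hilbert powers of Kuznetsov components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth cubic fourfold $X$ and every $n\geq2$, we determine all twisted hyperk\"ahler manifolds of ${\rm K3}^{[n]}$-type whose derived category is equivalent to the Hilbert power $\ka_X^{[n]}$ of the Kuznetsov component. The answer is a Torelli theorem, which for $n=2$ contains Galkin's conjecture on the Fano variety of lines. It yields a numerical criterion for the existence of such a manifold, produces equivalences in cases where $\ka_X$ has no moduli space of dimension $2n$, and disproves the untwisted extension of Galkin's conjecture to the LLSvS eightfold.
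\end{abstract}

\maketitle

The Kuznetsov component $\ka_X=\langle\ko_X,\ko_X(1),\ko_X(2)\rangle^\perp\subset\Db(X)$ of a smooth cubic fourfold $X\subset\PP^5$ is a non-commutative K3 surface, and Hodge theory decides when it is a commutative one. Let $N_X\subset\wH(\ka_X,\ZZ)$ be the algebraic part of its Mukai lattice. By \cite{AT,Huy,BLMNPS}, the category $\ka_X$ is the derived category of a twisted K3 surface if and only if $N_X$ contains a non-zero isotropic class, and of an untwisted one if and only if $N_X$ contains a hyperbolic plane $U$.\smallskip

The Hilbert powers $\ka_X^{[n]}$, see \S\,\ref{sec:powers}, can be geometric even when $\ka_X$ is not. Galkin conjectured that the Fano variety of lines $F_X$ satisfies
\begin{equation}\label{eqn:Galkin}
\Db(F_X)\cong\ka_X^{[2]}.
\end{equation}
Bottini and Huybrechts \cite[Thm.\ 0.3]{BH} proved this for generic $F_X$ with a rational Lagrangian fibration. Kemboi and Segal \cite{KS} then proved it for all $X$. See \cite{Ker} for an explicit kernel and \cite{LB} for Gushel--Mukai fourfolds.\smallskip

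For $n>2$, the candidates considered so far are moduli spaces of stable objects in $\ka_X$. Popov predicted $\Db(Z_X)\cong\ka_X^{[4]}$ for the LLSvS eightfold $Z_X$, see \cite[Rem.\ 1.1]{BH}. Zhang \cite{Zh} proposed a version for all moduli spaces that involves a Brauer twist, and proved it for K3 surfaces. Hartlieb and Shah \cite{HS} established it for moduli spaces on $\ka_X$ of Picard number two with a rational Lagrangian fibration of divisibility one. In this article we allow arbitrary twisted manifolds of ${\rm K3}^{[n]}$-type and impose no condition on $X$ or $n$.

\subsection{A Torelli theorem}
Extending the definition in \cite{BH} for $n=2$, we put
$$\wH(\ka_X^{[n]},\ZZ)\coloneqq\wH(\ka_X,\ZZ)\oplus^\perp\ZZ\cdot\delta,$$
where $\delta$ is of type $(1,1)$ and $(\delta)^2=2-2n$.

Let $Y$ be of ${\rm K3}^{[n]}$-type. We also write $\delta\in H^2(Y,\ZZ)$ for a parallel transport of half the exceptional divisor of a Hilbert scheme. For a B-field $B\in H^2(Y,\QQ)$, consider the following twist of the lattice $\Lambda_Y=\Lambda_{Y,0}$ of Taelman \cite{Ta} and Beckmann \cite{Beck}, cf.\ \cite{Zh}:
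$$\Lambda_{Y,B}\coloneqq\exp(B-\delta/2)\bigl(H^2(Y,\ZZ)\oplus U\bigr)\subset\wH(Y,\QQ)\coloneqq H^2(Y,\QQ)\oplus U_\QQ.$$
It carries the induced Hodge structure, with $U$ of type $(1,1)$. All these lattices have a cyclic discriminant group with a distinguished pair of generators $\pm\delta/(2n-2)$. We call an isometry \emph{admissible} if it respects these pairs. This is automatic if $n=2$ or if $n-1$ is a prime power.

\begin{thm}\label{thm1}
Let $X$ be a smooth cubic fourfold, let $Y$ be a projective hyperk\"ahler manifold of ${\rm K3}^{[n]}$-type with $n\geq2$, and let $\alpha\in\Br(Y)$ be the class of $B\in H^2(Y,\QQ)$. Then there exists a Fourier--Mukai equivalence
$$\Db(Y,\alpha)\cong\ka_X^{[n]}$$
if and only if there exists an admissible Hodge isometry $\Lambda_{Y,B}\cong\wH(\ka_X^{[n]},\ZZ)$.
\end{thm}

A Hodge isometry $\Lambda_{F_X}\cong\wH(\ka_X^{[2]},\ZZ)$ was constructed in \cite[Thm.\ 0.4 \& Prop.\ 3.4]{BH} as evidence for (\ref{eqn:Galkin}). By Theorem \ref{thm1}, whose proof does not use \cite{KS}, it implies (\ref{eqn:Galkin}).

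\subsection{Which Hilbert powers are geometric}
We call a pair $(Y,\alpha)$ with $\Db(Y,\alpha)\cong\ka_X^{[n]}$ and $Y$ of ${\rm K3}^{[n]}$-type a \emph{model} of $\ka_X^{[n]}$. Varieties of other deformation types are not considered here. For $0\ne v\in N_X$ let $d(v)$ be the positive generator of $(v.N_X)\subset\ZZ$.

\begin{thm}\label{thm2}
Let $X$ be a smooth cubic fourfold and $n\geq2$.
\begin{enumerate}
\item[(i)] The category $\ka_X^{[n]}$ has a model if and only if there exist a primitive class $v\in N_X$ and an integer $k\geq0$ with $(v)^2=k^2(2n-2)$.
\item[(ii)] It has an untwisted model if and only if $v$ can moreover be chosen such that $d(v)$ and $(v)^2/2$ are coprime.
\end{enumerate}
\end{thm}

Hilbert schemes of twisted K3 surfaces account for $k=0$ and moduli spaces for $k=1$. The values $k\geq2$ are needed as well. For example, $\ka_X^{[3]}$ has a model for every $X$ in the Hassett divisor $\kc_{48}$. For the very general such $X$, the category $\ka_X$ neither comes from a twisted K3 surface nor has a moduli space of dimension six, see Remark \ref{rem:48}.

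\begin{cor}\label{cor}
Let $X$ be a very general cubic fourfold. Then $\ka_X^{[n]}$ has a model if and only if $n-1$ is of the form $q$ or $3q$, where $q$ is a (possibly empty) product of primes $p\equiv1\,(3)$. It has an untwisted model exactly in the first case. In particular, $\Db(Z_X)\not\cong\ka_X^{[4]}$.
\end{cor}

The equivalences are constructed as follows. The moduli space $M$ of class $v$ has dimension $k^2(2n-2)+2$, which is in general too large for a model. However, following Markman and Mehrotra \cite{MM2}, it encodes $\ka_X$ in an algebra on $M\times M$ that deforms with $M$, also in non-algebraic directions. Guo and Zhang \cite{GZ} used this idea to prove the derived Torelli theorem for $\ka_X$ itself. We deform an equivalence along with this algebra over a neighbourhood of a compactified Jacobian. Verbitsky's ergodicity theorem \cite{Ve} then shows that $M$ occurs in such a neighbourhood. This is how genericity assumptions on $X$ are avoided.

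\subsection{Conventions and background}\label{sec:conv}
We work over $\CC$. All functors are of Fourier--Mukai type and are identified with their kernels.\footnote{For an exact linear equivalence $\Db(Y)\cong\ka_X^{[n]}$ this is automatic by \cite{Ka}.} The right adjoint of $\Phi$ is $\Phi^R$, and its action on cohomology is $\Phi^H$.

Brauer classes are represented by cocycles with values in roots of unity. These extend uniquely to small deformations. On a manifold $Y$ of ${\rm K3}^{[n]}$-type, such a cocycle has a class $B\in H^2(Y,\QQ)/H^2(Y,\ZZ)$, and Chern characters of twisted complexes are Hodge classes in $\exp(B)\cdot\ch(K_{\rm top}(Y))$. Tensoring with a root of a line bundle changes $B$ by a class in $\NS(Y)_\QQ$, and every such class arises in this way.

For a primitive isotropic $v\in N_X$, there exists an equivalence $\ka_X\cong\Db(S,\gamma)$ with a twisted K3 surface under which $v$ is the class of a point. It respects the distinguished components of the spaces of stability conditions, and $\gamma$ is trivial if $d(v)=1$, see \cite[Lem.\ 32.5 \& Prop.\ 33.1]{BLMNPS}. If $\rk N_X\geq15$, then $N_X$ contains $U^{\oplus2}$ by \cite[Cor.\ 1.13.5]{Nik}.

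%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hilbert powers and Hilbert schemes}

This section collects the basic properties of Hilbert powers and constructs models when the K3 category is that of a K3 surface.

\subsection{Defining the Hilbert powers}\label{sec:powers}
Let $\ka\subset\Db(V)$ be either $\ka_X\subset\Db(X)$ or the derived category of a projective K3 surface $V=S$. The Hilbert power $\ka^{[n]}$ is the category of $\Sn$-linearised objects in $\ka^{\boxtimes n}\subset\Db(V^n)$. Its Serre functor is $[2n]$. By Serre duality, $\DD(E)\coloneqq E^\vee(-1)$ is an anti-equivalence of $\ka_X$. Hence, if $(Y,\alpha)$ is a model of $\ka_X^{[n]}$, then so is $(Y,\alpha^{-1})$.

\begin{lem}\label{lem:conn}
Let $o\colon\ka^{[n]}\to\ka^{\boxtimes n}$ be the forgetful functor. Then $\Ext^\ast(o,o)$ is concentrated in even non-negative degrees and is one-dimensional in degree zero. Furthermore, every fully faithful functor $\Db(Y,\alpha)\to\ka^{[n]}$ is an equivalence.
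\end{lem}

\begin{proof}
By adjunction, $\Ext^\ast(o,o)=\bigoplus_{g\in\Sn}\Ext^\ast(\id,g)$, and each summand is a tensor product over the cycles of $g$. The categorical trace of a cyclic permutation of $\ka^{\boxtimes l}$ is $\HH_\ast(\ka)\cong\HH^\ast(\ka)[2]$. So, by Serre duality, a cycle of length $l$ contributes $\HH^\ast(\ka)[2-2l]$. As $\HH^\ast(\ka)$ has dimensions $1,22,1$ in degrees $0,2,4$ and vanishes otherwise, the first assertion follows. Taking invariants gives $\HH^0(\ka^{[n]})=\CC$. A connected Calabi--Yau category has no non-trivial semi-orthogonal decomposition \cite[Prop.\ 5.1]{Kuz}, which proves the second assertion.
\end{proof}

\subsection{The action on cohomology}\label{sec:LLV}
Let $Y$ be of ${\rm K3}^{[n]}$-type and write $U=\ZZ e\oplus\ZZ f$ with $e,f$ isotropic and $(e.f)=-1$. The Looijenga--Lunts--Verbitsky algebra $\so(\wH(Y,\QQ))$ acts on $H^\ast(Y,\QQ)$ and preserves the Mukai pairing, cf.\ \cite{Ta}. Cup product with $\lambda\in H^2$ is the element
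$$e\mapsto\lambda,\qquad\mu\mapsto(\lambda.\mu)f\ \text{ for }\mu\in H^2,\qquad f\mapsto0,$$
whose exponential we denote by $\exp(\lambda)$. The subalgebra $\so(H^2(Y,\RR))$ contains the Weil operators of all deformations of $Y$, and is spanned by those of the small deformations. The subring generated by $H^2$ is the representation of highest weight contained in ${\rm Sym}^n\wH$. Thus an isotropic $x\in\wH(Y,\CC)$ defines a line $\ell(x)=\CC x^n\subset H^\ast(Y,\CC)$, which determines $\CC x$. For example, $\ell(e)=H^0$, $\ell(f)=H^{4n}$, and $\ell(\sigma)=H^{2n,0}$ for the symplectic form $\sigma$.

We say that an equivalence $K\colon\Db(Y,\alpha)\to\Db(Y',\alpha')$ \emph{induces} an isometry $g\colon\wH(Y,\QQ)\to\wH(Y',\QQ)$ if $K^H$ is equivariant for the isomorphism of Lie algebras given by $g$. Then $g$ is a Hodge isometry, and $K$ also induces $-g$. We use the following two results.

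\begin{enumerate}
\item[(a)] Every untwisted equivalence between projective manifolds of ${\rm K3}^{[n]}$-type induces an isometry $g$ with $g(\Lambda_Y)=\Lambda_{Y'}$, see \cite{Ta} and \cite[Thm.\ 9.2]{Beck}.
\item[(b)] Identify $\Db(S)^{[n]}$ with $\Db(S^{[n]})$ by \cite{BKR}, normalised as in \cite[\S\,7]{Beck}, and identify $\wH(S,\ZZ)\oplus\ZZ\delta$ with $\Lambda_{S^{[n]}}$ by $\exp(-\delta/2)$. Then the Hilbert power of an equivalence $\Phi$ of K3 surfaces induces $\Phi^H\oplus\id$, and the sign character induces the reflection in $\delta$, see \cite[Prop.\ 7.1 \& Thm.\ 7.4]{Beck}.
\end{enumerate}

Consider the action $o^H\colon H^\ast(S^{[n]},\QQ)\to\wH(S,\QQ)^{\otimes n}$ of the forgetful functor, and let $o^\dagger$ be its adjoint for the Mukai pairings.

\begin{lem}\label{lem:equiv}
The map $o^H$ is $\so(\wH(S,\QQ))$-equivariant. For every isotropic $0\ne x\in\wH(S,\CC)$, the class $o^\dagger(x^{\otimes n})$ spans $\ell(x)$.
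\end{lem}

\begin{proof}
The kernel of $o$ is supported on $S^{[n]}\times_{S^{(n)}}S^n$, so $o^H$ commutes with the operators given by $\lambda\in H^2(S,\QQ)$. By (b), it also commutes with their conjugates under the spherical twist $T_\ko$, which exchanges $\QQ e$ and $\QQ f$. These operators generate $\so(\wH(S,\QQ))$.

The map $o^\dagger$ is the action of the induction functor, so $o^Ho^\dagger(x^{\otimes n})=n!\,x^{\otimes n}\ne0$. For $x\in H^{2,0}(S)$ the second assertion now follows by considering Hodge types, and the general case follows by equivariance.
\end{proof}

\subsection{Models of Hilbert schemes}
The next result is an application of Markman's hyperholomorphic bundles, in the manner of \cite{MSYZ,Zh}.

\begin{prop}\label{prop:K3}
Let $S$ be a projective K3 surface, let $H\in\NS(S)$ be primitive with $(H)^2=k^2(2n-2)$ and $k>0$, and put $v_0\coloneqq(0,H,0)$. Then there exists an equivalence $K\colon\Db(Y,\alpha)\to\Db(S^{[n]})$, with $Y$ projective of ${\rm K3}^{[n]}$-type, that induces an admissible Hodge isometry $g\colon\Lambda_{Y,B}\to\Lambda_{S^{[n]}}$ with
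$$g(f)=v_0+k\delta\quad\text{and}\quad g(e)\in\QQ\cdot(v_0-k\delta).$$
\end{prop}

\begin{proof}
Put $r\coloneqq(H)^2\geq2$. Tensoring with $\ko(-H)$ and applying $T_\ko$ sends $v_0$ to $(r,H,0)$. By (b), the first condition therefore amounts to realising the primitive class
$$(r,H,0)+k\delta=r\exp(\mu)e,\qquad\mu\coloneqq(H+k\delta)/r-\delta/2,$$
as $g(f)$. Choose $y\in H^2(S,\ZZ)$ with $(y)^2=0$ and $(y.H)=1$. Then $x\coloneqq H+k\delta+ry$ satisfies $(x)^2=2r$ and $(x.y)=1$.

Let $S_1$ be a K3 surface with $\Pic(S_1)=\ZZ h$ and $(h)^2=2r$, and let $S_2$ be the fine moduli space of stable bundles with Mukai vector $(r,h,1)$. The universal bundle gives an equivalence $\Db(S_2^{[n]})\cong\Db(S_1^{[n]})$, which by (b) induces an admissible isometry. Its kernel $\ku^{[n]}$ is locally free, and its slope $c_1/{\rm rk}$ along $S_1^{[n]}$ is $h/r-\delta/2$ modulo integral classes. By Eichler's criterion \cite[Prop.\ 3.3]{GHS} and \cite[\S\,9]{Ma1}, there exists a parallel transport $H^2(S_1^{[n]},\ZZ)\to H^2(S^{[n]},\ZZ)$ with $h\mapsto x$.

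According to \cite{Ma4} and \cite[Thm.\ 1.3]{MSYZ}, cf.\ \cite[\S\,3.3]{Zh}, any such parallel transport is realised by a deformation of $S_2^{[n]}\times S_1^{[n]}$ to a projective product $Y\times S^{[n]}$, along which $\ku^{[n]}$ deforms to a twisted bundle $K$ that is the kernel of an equivalence. The twist is given by the transported slope. Along $S^{[n]}$ this slope is congruent to the algebraic class $\mu$ modulo integral classes. So we can normalise $K$ to be untwisted and of slope $\mu$ along $S^{[n]}$.

Up to the exponentials of a B-field on $Y$ and of an integral class on $S^{[n]}$, the class $\ch(K)$ is the transport of $\ch(\ku^{[n]})$. Hence $K$ induces an admissible Hodge isometry $g\colon\Lambda_{Y,B}\to\Lambda_{S^{[n]}}$. Since $K$ maps points to bundles of slope $\mu$, the primitive class $g(f)$ is $\pm r\exp(\mu)e$. We are free to choose the sign.

Finally, once $g(f)=v_0+k\delta$, the class $g^{-1}(v_0-k\delta)$ is isotropic, of type $(1,1)$, and not orthogonal to $f$. It is thus a multiple of $\exp(\lambda)e$ with $\lambda\in\NS(Y)_\QQ$. Tensoring with a root of a line bundle on $Y$, we achieve $\lambda=0$.
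\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deforming Fourier--Mukai kernels}

Both implications of Theorem \ref{thm1} rely on the semiregularity theorem. It is due to Buchweitz and Flenner \cite{BF1} for sheaves, and has been extended to complexes and to twisted and equivariant settings in \cite{BLM,Pe,Pr}. As we need convergent deformations over non-algebraic families, we include a proof. It combines Kuranishi's method with Chern--Weil theory, the latter as in \cite{BLM}.

\subsection{Semiregularity in K\"ahler families}
Let $\kz\to D$ be a fibre product of families of compact K\"ahler manifolds over a polydisc, with $Z_0$ projective, and let $\mathfrak S$ be a group permuting equal factors. Let $G_0$ be a linearised perfect complex on $Z_0$, twisted by an invariant cocycle with values in roots of unity. We call $G_0$ \emph{semiregular} if the map
$${\rm sr}\colon\Ext^2(G_0,G_0)^{\mathfrak S}\to\bigoplus\nolimits_qH^{q+2}(Z_0,\Omega^q),\qquad\xi\mapsto{\rm tr}\bigl(\xi\circ\exp(-{\rm At}(G_0))\bigr),$$
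is injective. Let $b(t)$ be a family of closed invariant two-forms on $Z_0$, holomorphic in $t\in D$, with $b(0)=0$. Except in Lemma \ref{lem:adm}, we will take $b=0$.

\begin{prop}\label{prop:sr}
Assume that $G_0$ is semiregular and that $\ch(G_0)\exp(b(t))\in\bigoplus H^{p,p}(Z_t)$ for all $t$. Then, after shrinking $D$, the complex $G_0$ extends to a linearised perfect complex on $\kz$. Its twist is the given one multiplied by the image of $b^{0,2}$ under the exponential map.
\end{prop}

\begin{proof}
Choose an equivariant $C^\infty$-trivialisation $\kz\cong Z_0\times D$ with holomorphic slices $\{z\}\times D$. The Hodge filtration $F_t$ of $Z_t$ on the smooth forms on $Z_0$ then varies holomorphically, and $A^{0,\ast}(Z_0)$ is a complement of $F^1_t$.

Represent $G_0$ by a bounded complex $(E,d_E)$ of linearised twisted bundles. Choose invariant metrics and let $\nabla$ be the Chern connection. Consider the elliptic complex
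$$C^i\coloneqq\bigoplus\nolimits_{q+j=i}A^{0,q}\bigl(Z_0,{\mathcal E}nd^j(E)\bigr)^{\mathfrak S},\qquad P\coloneqq[\bar\partial_E+d_E,\,\cdot\,],$$
which computes $\Ext^\ast(G_0,G_0)^{\mathfrak S}$. For $a\in C^1$ decompose
$$R(t,a)\coloneqq(\nabla+d_E+a)^2-2\pi i\,b(t)=\Omega(t,a)+\Xi(t,a)$$
with $\Omega\in C^2$ and $\Xi\in F_t^1$. Then $\Omega$ is holomorphic in $(t,a)$ and involves at most one derivative of $a$. It vanishes at $(0,0)$, where its derivative with respect to $a$ is $P$. Modulo $F_0^2$ and up to sign, $\Xi(0,0)$ represents the Atiyah class.

The implicit function theorem in Sobolev spaces gives a holomorphic solution $a(t)\in{\rm im}(P^\ast)$ of $P^\ast\Omega(t,a)=0$ with $a(0)=0$. It also solves $P^\ast\Omega(t,a)+PP^\ast a=0$, which is elliptic for small $t$. So it is smooth on $Z_0\times D$.

We claim that $\Omega(t)\coloneqq\Omega(t,a(t))$ vanishes. If not, then on some line through the origin $\Omega(t)=t^j\Omega_j+O(t^{j+1})$ with $j\geq1$ and $\Omega_j\ne0$. The Bianchi identity modulo $F_t^1$ gives $P\Omega_j=0$. As also $P^\ast\Omega_j=0$, the class of $\Omega_j$ in $\Ext^2(G_0,G_0)^{\mathfrak S}$ is non-zero.

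Up to a non-zero constant, the closed form ${\rm str}(R^{q+1})$ represents the part of degree $2q+2$ of $\ch(G_0)\exp(b(t))$, and
$${\rm str}(R^{q+1})\equiv(q+1)\,{\rm str}(\Omega\,\Xi^q)+O(t^{2j})\mod F_t^{q+1}.$$
Let $N=\dim Z_0$. Any harmonic form $\eta_0$ of type $(N-q,N-q-2)$ on $Z_0$ extends to a continuous family of harmonic forms $\eta_t$ of the same type on $Z_t$. We have $\eta_t\wedge F_t^{q+1}=0$ and, by assumption, $\int\eta_t\wedge{\rm str}(R^{q+1})=0$. Dividing by $t^j$ and letting $t\to0$ gives
$$\int\eta_0\wedge{\rm str}\bigl(\Omega_j\,\Xi(0,0)^q\bigr)=0.$$
By Serre duality ${\rm sr}(\Omega_j)=0$, a contradiction.

Thus $\nabla+d_E+a(t)$ modulo $F_t^1$, together with $\bar\partial$ in the direction of $D$, is an anti-holomorphic superconnection on $\kz$ with scalar curvature $2\pi i\,b^{0,2}$. Locally it becomes flat after subtracting a $\bar\partial$-primitive of this form, and is then isomorphic to a complex of holomorphic bundles \cite[Lem.\ 4.5]{Bl}. It therefore defines the required twisted perfect complex.
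\end{proof}

\subsection{Kernels of equivalences}\label{sec:HH}
We use the Hochschild--Kostant--Rosenberg isomorphism $\HH_i\cong\bigoplus_{p-q=i}H^{p,q}$. Up to a Todd factor, it identifies ${\rm sr}$ with the trace map $\Ext^2(G,G)\to\HH_{-2}$, which is linear over Hochschild cohomology \cite{BF2}. The twisted case reduces to the untwisted one by pull-back to a Brauer--Severi variety. So, if $G$ is the kernel of a functor and $\xi$ is a class in $\HH^2$ of its source or target, then ${\rm sr}(\xi)$ is the correspondence $G^H\circ\xi$ or $\xi\circ G^H$, respectively.

For $Y$ of ${\rm K3}^{[n]}$-type, $\HH^2(Y,\alpha)\cong\HH_{2n-2}(Y,\alpha)$ has dimension $23$, and the pairing $\HH^2\times\HH_{2-2n}\to\HH_{-2n}=H^{0,2n}$ is perfect.

\begin{lem}\label{lem:sr}
Let $\Theta\colon\Db(Y,\alpha)\to\ka^{[n]}$ be an equivalence, viewed as a linearised complex on $Y\times V^n$. Then $\Theta^H\colon H^\ast(Y)\to H^\ast(V^n)$ is injective on $H^{2n,0}$ and on $H^{0,2n}$, and $\Theta^H\circ\xi\ne0$ for all $0\ne\xi\in\HH^2(Y,\alpha)$. In particular, $\Theta$ is semiregular. The same holds for an equivalence $\Db(Y,\alpha)\to\Db(Y',\alpha')$.
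\end{lem}

\begin{proof}
The composition of induction and $o$ is $\bigoplus_{g\in\Sn}g$. So the image of $\Theta^H$ contains the line $\HH_{\pm2}(\ka)^{\otimes n}$, which gives the first assertion. The second follows from the perfect pairing above, and semiregularity from $\Ext^2(\Theta,\Theta)^{\Sn}=\HH^2(Y,\alpha)$. In the last case, $\Theta^H$ is bijective and the same argument applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Models attached to isotropic classes}

In this section we prove the following existence result, which is the main step towards Theorem \ref{thm1}.

\begin{thm}\label{thm:exist}
Let $v\in N_X$ be primitive with $(v)^2=k^2(2n-2)$ and $k\geq0$. Then $\ka_X^{[n]}$ has a model $(Y,\alpha)$ for which there exists an admissible Hodge isometry $\Lambda_{Y,B}\cong\wH(\ka_X^{[n]},\ZZ)$ with $f\mapsto v+k\delta$.
\end{thm}

Until \S\,\ref{sec:end} we assume $k>0$ and $\rk N_X\leq14$, and we put $m\coloneqq k^2(n-1)+1\geq2$.

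\subsection{Markman's sheaf}\label{sec:Markman}
Let $M$ be a smooth projective moduli space of dimension $2m$ of stable objects in $\ka$, with twisted universal family $\ke$. It is of ${\rm K3}^{[m]}$-type, with $H^2(M,\ZZ)$ the orthogonal complement of its Mukai vector \cite[Thm.\ 29.2]{BLMNPS}. Let $\kf$ be the complex on $M\times M$ with fibres ${\rm R}\Hom(\ke_x,\ke_y)$. After tensoring $\ke$ with a twisted line bundle, we may assume that its twist $\theta$ takes values in $\mu_{2m-2}$ and that $\det(\kf)$ is trivial. The family $\ke$ defines a functor $\Phi\colon\Db(M,\theta^{-1})\to\ka$, and
$$A\coloneqq\Phi^R\Phi\cong\kf[2m]$$
is an algebra with respect to convolution. From now on we suppress $\theta$.

Off the diagonal, $\kf[1]$ is a vector bundle of rank $2m-2$. Near the diagonal, $\kf$ is represented by
\begin{equation}\label{eqn:local}
\ko\xrightarrow{\ x\ }\ko^{\oplus2m}\xrightarrow{\ x^tJ\ }\ko,
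\end{equation}
where the entries of $x$ generate the ideal of the diagonal and $J$ is an invertible alternating matrix lifting the symplectic form. Hence $W\coloneqq{\mathcal H}^1(\kf)$ is reflexive, is flat in families over curves, and sits in an exact triangle
\begin{equation}\label{eqn:triangle}
W[-1]\to\kf\to\ko_\Delta[-2].
\end{equation}
See \cite[Prop.\ 4.1]{Ma2} for sheaves and \cite[Prop.\ 3.1 \& Lem.\ 3.2]{GZ} for K3 categories. The latter is stated for $m=2$, but its proof only uses the Kodaira--Spencer isomorphism and Serre duality and applies to all $m\geq2$. By \cite[Thm.\ 1.4]{Ma3}, this local structure makes $W$ slope stable with respect to every K\"ahler class $(\omega,\omega)$.

We need the following result, see \cite[Thm.\ 1.9 \& 1.11]{MMV} and \cite[Thm.\ 1.9 \& \S\,4]{MM1}, cf.\ \cite[\S\,4.2]{GZ}.

\begin{thm}[Markman--Mehrotra--Verbitsky]\label{thm:MMV}
Every manifold $M$ of ${\rm K3}^{[m]}$-type carries a canonical unordered pair $\{{\mathcal E}nd(W),{\mathcal E}nd(W^\vee)\}$ of algebras on $M\times M$, where $W$ is a stable twisted reflexive sheaf of rank $2m-2$. For a moduli space of Gieseker stable sheaves on a K3 surface, one can take $W={\mathcal H}^1(\kf)$.

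If $M$ has Picard number $\rho<21$, then $\Ext^1(W,W)=0$ and $W$ extends to a flat family over a neighbourhood of $0\in\Def(M)$. Its fibres represent the canonical pair at all points with $\rho<21$.
\end{thm}

We call $W$ and $W^\vee$ the \emph{canonical sheaves} and normalise them to have trivial determinant. They are then twisted by a class with values in $\mu_{2m-2}$, which is locally constant in families. Since $M$ is simply connected, the normalised sheaf is determined by its algebra. The next lemma is proved as in \cite[Prop.\ 4.2]{GZ}.

\begin{lem}\label{lem:compare}
There exists a $v$-generic stability condition on $\ka_X$ whose moduli space $M$ of class $v$ has the following properties. The sheaf ${\mathcal H}^1(\kf)$ is canonical, and $H^2(M,\ZZ)=v^\perp\subset\wH(\ka_X,\ZZ)$ is Markman's embedding \cite[Cor.\ 9.5]{Ma1}.
\end{lem}

\begin{proof}
By the local Torelli theorem and the density of rational subspaces, there exists a small deformation $X'$ of $X$ along which $N_X$ stays algebraic and with $\rk N_{X'}=15$. Then $\ka_{X'}\cong\Db(S)$, and we can choose the equivalence such that $v$ has positive rank. Choose a stability condition in a Gieseker chamber for $v$. By \cite[Cor.\ 32.1]{BLMNPS}, the Gieseker moduli space is a fibre of a smooth proper family $\km\to C$ of moduli spaces over a connected curve, another fibre of which is a moduli space $M$ of class $v$ on $\ka_X$. This gives the second property.

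The set $C^\circ\subset C$ of points with $\rho<21$ contains both points. Its complement is countable, so it is connected. Around any point of $C^\circ$, extend a canonical sheaf to a family $W'$ over a disc. Suppose that $W_c={\mathcal H}^1(\kf_c)$ is canonical for one point $c\in C^\circ$ of this disc, say $W_c\cong W'_c$. By rigidity, the same holds near $c$. By semi-continuity, $\Hom(W_{c'},W'_{c'})\ne0$ on the whole disc. A non-zero map between stable reflexive sheaves of the same rank with trivial determinant is an isomorphism. So the locus where $W_c$ is canonical is open and closed in $C^\circ$, and it contains the Gieseker point.
\end{proof}

\subsection{Deformations of a compactified Jacobian}\label{sec:Jac}
Let $S$ be a K3 surface with $\Pic(S)=\ZZ H$, where $H$ is ample and $(H)^2=2m-2$. Let $M_0$ be the moduli space of stable sheaves with Mukai vector $v_0=(0,H,0)$, and define $\Phi_0$ and $A_0$ as above. By \cite[Thm.\ A]{ADM},
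\begin{equation}\label{eqn:P}
\Phi_0\Phi_0^R\cong\id\oplus\id[2]\oplus\cdots\oplus\id[2m-2].
\end{equation}

Proposition \ref{prop:K3} provides an equivalence $K\colon\Db(Y_0,\alpha_0)\to\Db(S^{[n]})$, which we denote by $\Theta_0$ when its target is viewed as $\Db(S)^{[n]}$. The induced isometry $g$ restricts to a Hodge isometry
$$H^2(Y_0,\QQ)\cong v_0^\perp\otimes\QQ\cong H^2(M_0,\QQ).$$
We use it to identify $\Def(Y_0)$ and $\Def(M_0)$ with a polydisc $D$, over which we have the two families $\ky$ and $\km$. The cocycle of $\alpha_0$ defines classes $\alpha_t$ on all $Y_t$.

\begin{prop}\label{prop:open}
After shrinking $D$, the following holds. If the moduli space $M$ of Lemma \ref{lem:compare} is isomorphic to $M_t$ for some $t\in D$, then $(Y_t,\alpha_t)$ is a model of $\ka_X^{[n]}$.
\end{prop}

\begin{proof}
We shrink $D$ finitely many times, independently of $X$. We repeatedly use Grauert's theorem in the following form. If $\Ext^{i\pm1}$ between two perfect complexes vanish on the central fibre, then the relative $\Ext^i$ is free near $0$ and commutes with base change.\smallskip

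\emph{Step 1: The algebra deforms uniquely.} By Theorem \ref{thm:MMV}, the sheaf $W_0$ extends to $\km\times_D\km$. The sheaves ${\mathcal E}xt^i(\ko_\Delta,\kf_0)$ vanish for $i<2m$ and are locally free on $\Delta$. So (\ref{eqn:triangle}) gives
$${\mathcal E}xt^i(\ko_\Delta,W_0)=0,\ 0,\ \ko_{M_0},\ T_{M_0}\quad\text{for }i=0,1,2,3.$$
For $m=2$ and $i=3$, the triangle only gives an inclusion of $T_{M_0}$ with torsion free cokernel. In this case (\ref{eqn:local}) and the Koszul complex give local resolutions $\ko\to\ko^{\oplus4}\to\ko^{\oplus5}$ of $W_0$. Hence ${\mathcal E}xt^3(\ko_\Delta,W_0)\cong{\mathcal T}or_1(\ko_\Delta,W_0)$ has rank at most four, and the cokernel vanishes.

It follows that $\Ext^i(\ko_\Delta,W_0)=0,\CC,0$ for $i=1,2,3$. So the class of (\ref{eqn:triangle}) extends, and $A_0$ extends to a perfect complex $A$ on $\km\times_D\km$. Each $A_t[-2m]$ is the only non-split extension of $\ko_\Delta[-2]$ by $W_t[-1]$.

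By adjunction and (\ref{eqn:P}), for every $j\geq0$ the space
$$\Ext^\ast(A_0^{\ast j},A_0)\cong\Ext^\ast\bigl((\Phi_0\Phi_0^R)^{j+1},\id\bigr)$$
is a sum of copies of $\HH^\ast(S)[-2i]$ with $i\geq0$, and $i=0$ occurs once. So $\Hom(A^{\ast j},A)$ is free of rank one and commutes with base change. Lift the unit and the product of $A_0$ to $u$ and $\mu$. Then $\mu(u\ast1)$ and $\mu(1\ast u)$ are invertible functions, and composing with $u$ shows that they are equal. Rescaling $u$, we make both equal to one. The two products $A^{\ast3}\to A$ differ by a function, and composing with $u\ast u\ast1$ shows that it is one. Thus $A$ is an algebra. Since $\Hom(A_t\ast A_t,A_t)=\CC\mu_t$, any other unital algebra structure on $A_t$ is isomorphic to this one.\smallskip

\emph{Step 2: The kernel deforms.} Put $\Psi_0\coloneqq\Phi_0^{\boxtimes n}$ and consider the linearised complex
$$G_0\coloneqq\Psi_0^R\Theta_0\quad\text{on }Y_0\times M_0^n.$$
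Its action on cohomology is $G_0^H=\phi^{\otimes n}\circ o^H\circ K^H$, where $\phi\coloneqq(\Phi_0^R)^H$. We check the two hypotheses of Proposition \ref{prop:sr}.

Let $\mathfrak h\coloneqq\so(v_0^\perp\otimes\RR)$. By (\ref{eqn:P}) we have $\Phi_0^H\circ\phi=m\cdot\id$. So $\phi$ is injective and has the same image as $A_0^H$. As $A_0$ deforms, $A_0^H$ commutes with the Weil operators of all $M_t$, and its image is $\mathfrak h$-invariant. Modulo $H^{>2}(M_0)$, the map $\phi$ is the Mukai isometry on $v_0^\perp$, up to sign, and it sends $v_0$ to a generator of $H^0$ because $\det(\kf_0)$ is trivial. Hence $\phi$ is $\mathfrak h$-equivariant. By Lemma \ref{lem:equiv} and Proposition \ref{prop:K3}, so is $G_0^H$. Therefore $\ch(G_0)$ is a Hodge class on all $Y_t\times M_t^n$.

By (\ref{eqn:P}) we also have
\begin{equation}\label{eqn:R}
\Psi_0G_0\cong\Theta_0\otimes R,\qquad R\coloneqq(\CC\oplus\CC[2]\oplus\cdots\oplus\CC[2m-2])^{\otimes n}.
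\end{equation}
The graded $\Sn$-representation $R$ is trivial in degree $0$ and is the permutation representation in degree $-2$. Forgetting linearisations, $\Ext^\ast(\Theta_0,\Theta_0)\cong\Ext^\ast(o,o)$. So, by Lemma \ref{lem:conn},
$$\Ext^2(G_0,G_0)^{\Sn}\cong\Ext^2(\Theta_0\otimes R,\Theta_0)^{\Sn}\cong\HH^2(Y_0,\alpha_0)\oplus\CC$$
has dimension $24$.

Let $\bar\sigma\in H^2(M_0^n,\ko)$ be the sum of the pull-backs of a generator $\bar\sigma_M$ of $H^2(M_0,\ko)$. To prove that $G_0$ is semiregular, it suffices by \S\,\ref{sec:HH} to show that
$$G_0^H\circ\xi+c\,\bar\sigma\cdot G_0^H=0,\qquad\xi\in\HH^2(Y_0,\alpha_0),\ c\in\CC,$$
implies $\xi=0$ and $c=0$. Evaluate on $H^{0,2n}(Y_0)$. This line is killed by $\xi$. By Lemma \ref{lem:sr}, it is mapped by $G_0^H$ onto $\CC\tau^{\otimes n}$, where $\tau\in\phi(H^{0,2}(S))$ has lowest term $\bar\sigma_M$. Since $\bar\sigma_M^2\ne0$, we have $\bar\sigma\cdot\tau^{\otimes n}\ne0$, and so $c=0$. Then $\xi=0$ by Lemma \ref{lem:sr} and the injectivity of $\phi$.

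Thus $G_0$ extends to a linearised complex $G$ on $\ky\times_D\km\times_D\cdots\times_D\km$.\smallskip

\emph{Step 3: The equivalence splits off.} Let $T\coloneqq A^{\boxtimes n}$. We view $G$ as a functor with values in linearised objects and consider the algebra $Q\coloneqq G^RTG$ on $\ky\times_D\ky$. On the central fibre, $Q_0=(\Psi_0G_0)^R\Psi_0G_0$ and
$$\Ext^\ast(\ko_\Delta,Q_0)\cong\Ext^\ast(\Psi_0G_0,\Psi_0G_0)^{\Sn}.$$
By (\ref{eqn:R}) and Lemma \ref{lem:conn}, this vanishes in odd degrees. So $\Hom(\ko_\Delta,Q)$ is a finite free algebra over the Henselian ring $\ko_{D,0}$ and commutes with base change. The projector onto the summand $\Theta_0$ of (\ref{eqn:R}) therefore lifts to an idempotent $\varepsilon$. Left and right multiplication by $\varepsilon$ cut out a direct summand $\varepsilon Q\varepsilon$ of $Q$, and $\varepsilon$ defines a morphism
\begin{equation}\label{eqn:unit}
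\ko_\Delta\to\varepsilon Q\varepsilon.
\end{equation}
On the central fibre this is the unit $\id\to\Theta_0^R\Theta_0$, which is invertible. So (\ref{eqn:unit}) is invertible over $D$.

Assume now $M\cong M_t$. Replacing the universal family $\ke$ on $M$ by $\DD(\ke)$ replaces ${\mathcal H}^1(\kf)$ by its dual. By Lemma \ref{lem:compare} we may thus assume ${\mathcal H}^1(\kf)\cong W_t$. The triangle (\ref{eqn:triangle}) does not split, because $\kf$ has Tor-amplitude $[0,2]$. So, by Step 1, the universal functor $\Phi\colon\Db(M)\to\ka_X$ satisfies $\Phi^R\Phi\cong A_t$ as algebras.

The manifold $Y_t$ is projective, because $H^2(Y_t,\QQ)$ and $H^2(M,\QQ)$ are Hodge isometric. For $\Psi\coloneqq\Phi^{\boxtimes n}$ we have $Q_t\cong(\Psi G_t)^R\Psi G_t$. Hence $\varepsilon_t$ defines a direct summand
$$\Theta\colon\Db(Y_t,\alpha_t)\to\ka_X^{[n]}$$
of $\Psi G_t$, and the fibre of (\ref{eqn:unit}) over $t$ is the unit $\id\to\Theta^R\Theta$. So $\Theta$ is fully faithful, and it is an equivalence by Lemma \ref{lem:conn}.
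\end{proof}

\subsection{Ergodicity}
Let $L$ be a lattice of signature $(3,b)$ with $b\geq3$, let $\Gamma\subset{\rm O}(L)$ be of finite index, and let $w\in L$ be a positive class. We view periods as oriented positive planes $P\subset L_\RR$. Verbitsky's application of Ratner's theorem gives the following, see \cite[Erratum, Thm.\ 2.5]{Ve} and \cite[Prop.\ 8.5]{BL}:
\begin{equation}\label{eqn:Ratner}
\text{If }P\cap L\subset\ZZ w,\text{ then }\overline{\Gamma\cdot P}\text{ contains every period }P'\text{ with }w\in P'.
\end{equation}

\begin{prop}\label{prop:erg}
Let $M$ be projective of ${\rm K3}^{[m]}$-type with $\rho(M)\leq13$. Then there exists $M_0$ as in \S\,\ref{sec:Jac} such that $M\cong M_t$ for points $t\in\Def(M_0)$ arbitrarily close to $0$.
\end{prop}

\begin{proof}
Let $L\coloneqq H^2(M,\ZZ)$, with monodromy group $\Gamma$. Then $M$ defines a point $y$, with period $P$, in a connected component $\mathfrak M$ of the moduli space of marked manifolds. The period map on $\mathfrak M$ is a surjective local isomorphism, and two points with the same period coincide if their K\"ahler cones meet \cite{Ma1}. Moreover, there is a $\Gamma$-invariant set $\Sigma\subset L$ such that each K\"ahler cone is a chamber of the positive cone for the hyperplanes orthogonal to $\Sigma\cap H^{1,1}$, see \cite{AV}. As $P$ is not rational, we can choose a positive class $w$ in the transcendental lattice $T(M)$ with $P\cap L\subset\ZZ w$.

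We first find a point in $\overline{\Gamma y}$ that is determined by its period. Let $h$ be ample on $M$ and let $L'$ be the saturation of $T(M)\oplus\ZZ h$. Choose a very general period $P'\subset L'_\RR$ containing $w$, and a point $z\in\mathfrak M$ over it. Then $P'\cap L\subset\QQ w$, and the Picard group of $z$ is $L'^\perp\subset\Pic(M)\cap h^\perp$, which does not meet $\Sigma$. So the K\"ahler cone of $z$ is the whole positive cone, and $z$ is the only point over $P'$.

By (\ref{eqn:Ratner}) for $L'$, there exist $\gamma_i\in\Gamma$ acting trivially on $L'^\perp$ with $\gamma_iP\to P'$. Let $z_i\to z$ be points with periods $\gamma_iP$. As $z$ has a K\"ahler class in $L'_\RR$, the point $z_i$ has a K\"ahler class $\omega_i\in L'_\RR$ for $i\gg0$. The class $\gamma_i^{-1}\omega_i$ lies in the positive cone of $M$ and pairs with $\Pic(M)$ like a positive multiple of $h$. So it is a K\"ahler class on $M$, and $z_i=\gamma_iy$. Hence $z\in\overline{\Gamma y}$.

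Next we choose $M_0$. Its second cohomology is $v_0^\perp=U\oplus H^\perp$, where $H^\perp\subset H^2(S,\ZZ)$ contains a second copy of $U$. The group ${\rm SL}_2(\ZZ)^2$ acts on $U^{\oplus2}\cong{\rm Mat}_2(\ZZ)$ by monodromy operators and, by the theory of elementary divisors, moves any class into $H^\perp$. So $M_0$ has a marking in $\mathfrak M$ with $w\in H^\perp$. The very general period in $H^\perp$ containing $w$ belongs to a K3 surface of Picard number one. We deform $(S,H)$ to such a surface inside the Zariski open locus where all curves in $|H|$ are integral. This gives a point $y_0\in\mathfrak M$ of the required type whose period contains $w$.

By (\ref{eqn:Ratner}), this period is a limit of translates of $P'$. Each translate of $z$ is the only point over its period. Therefore $y_0\in\overline{\Gamma z}\subset\overline{\Gamma y}$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:exist}}\label{sec:end}
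If $k=0$, then $\ka_X\cong\Db(S,\gamma)$ with $v$ the class of a point. By \cite[Prop.\ 1.2]{BH}, the pair $(S^{[n]},\gamma^{[n]})$ is a model. As $\delta$ is algebraic, its lattice is $\wH(S,\gamma,\ZZ)\oplus\ZZ\delta$.

If $k>0$ and $\rk N_X\geq15$, then $U^{\oplus2}\subset N_X$. By elementary divisors, $N_X$ contains a hyperbolic plane orthogonal to $v$. So we can write $\ka_X\cong\Db(S)$ with $v=(0,H,0)$, and Proposition \ref{prop:K3} applies.

In the remaining case, let $M$ be as in Lemma \ref{lem:compare}. Then $\rho(M)=\rk N_X-1\leq13$. Propositions \ref{prop:erg} and \ref{prop:open} give an isomorphism $M\cong M_t$ and a model $(Y_t,\alpha_t)$. By \cite[Cor.\ 9.5]{Ma1}, the parallel transport $H^2(M_0,\ZZ)\cong H^2(M,\ZZ)$ extends to an isometry $\wH(S,\ZZ)\cong\wH(\ka_X,\ZZ)$. After possibly multiplying by $-1$, it sends $v_0$ to $v$. Composing with $g$ gives an admissible isometry $\Lambda_{Y_t,B}\cong\wH(\ka_X^{[n]},\ZZ)$ with $f\mapsto v+k\delta$. It respects the Hodge structures by the choice of the identification $\Def(Y_0)\cong\Def(M_0)$.\qed

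%%%%%%%%%%%%%%%%%%%%%%%%
\section{Mukai lattices}

We now show that every model comes with an admissible Hodge isometry, and then deduce the results stated in the introduction. As suggested for Hilbert squares in \cite[\S\,1.3]{BH}, we deform the equivalence until both sides are derived categories of varieties.

\subsection{Equivalences preserving the class of a point}
The next proof passes to generic twisted deformations, an idea used for K3 surfaces by Huybrechts, Macr\`i, and Stellari \cite{HMS}.

\begin{lem}\label{lem:adm}
Let $K\colon\Db(Y)\to\Db(Y')$ be an equivalence between projective manifolds of ${\rm K3}^{[n]}$-type that induces an isometry $g$ with $g(f)=f$. Then $g$ is admissible.
\end{lem}

\begin{proof}
It suffices to show that the isometry $\bar g$ induced on $f^\perp/f=H^2$ is a parallel transport. After tensoring $K$ with a root of a line bundle, we may assume $g=\bar g\oplus\id_U$. Then $\ch(K)$ stays a Hodge class over the graph of $\bar g$ in $\Def(Y)\times\Def(Y')$, and
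\begin{equation}\label{eqn:lambda}
\ch(K)\cdot(p_1^\ast\lambda-p_2^\ast\bar g\lambda)=0\quad\text{for all }\lambda\in H^2(Y,\CC).
\end{equation}
Let $\lambda$ generate $H^{0,2}(Y)$. We apply Lemma \ref{lem:sr} and Proposition \ref{prop:sr} with a form $b$ representing $s(p_1^\ast\lambda-p_2^\ast\bar g\lambda)$, where $s$ is an additional parameter. This gives twisted complexes $K_{t,s}$ on $Y_t\times Y'_t$.

Choose first $t$ and then $s$ small and very general. We claim that all twisted coherent sheaves on $Y_t$ have finite support. Let $\sigma$ and $\omega$ be a symplectic and a K\"ahler form on $Y_t$, and let $Z\subset Y_t$ be irreducible of dimension $d>0$. If $\sigma|_Z=0$, then $[Z]\cdot\sigma=0$. For very general $t$ this forces $[Z]\cdot H^2=0$, which is absurd. So $d\geq2$ and
$$I\coloneqq\int_Z\sigma\bar\sigma\omega^{d-2}>0.$$
Up to torsion, the twist on $Y_t$ is given by $s'\bar\sigma$, where $s'$ is a fixed non-zero multiple of $s$. Suppose that $Z$ lies in the support of a twisted sheaf, and let $j\colon\tilde Z\to Y_t$ be a resolution of $Z$. The pull-back of the sheaf has positive rank, so its determinant shows that the twist is torsion on $\tilde Z$. Thus $s'j^\ast\bar\sigma=c^{0,2}$ for some $c\in H^2(\tilde Z,\QQ)$, and $s'I=\int j_\ast c\cdot\sigma\omega^{d-2}$. As $[Z]$ and $j_\ast c$ are rational classes on $Y_t$, this leaves only countably many values of $s$. The claim follows, and it holds for $Y'_t$ as well.

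The restrictions of $K_{t,s}$ to the fibres of either projection have non-zero Chern character and finite support. By semi-continuity, they have only scalar endomorphisms, so each is supported at exactly one point. Hence the support of $K_{t,s}$ is the graph of an isomorphism $\varphi\colon Y_t\to Y'_t$, and the leading term of $\ch(K)$ is a non-zero multiple of its class. Now (\ref{eqn:lambda}) gives $\bar g=\varphi_\ast$.
\end{proof}

\subsection{The Mukai lattice of a model}

\begin{prop}\label{prop:nec}
For every model $(Y,\alpha)$ of $\ka_X^{[n]}$ there exists an admissible Hodge isometry $\Lambda_{Y,B}\cong\wH(\ka_X^{[n]},\ZZ)$.
\end{prop}

\begin{proof}
Let $\Theta$ be the kernel of an equivalence, twisted by a cocycle of class $B$, and let $h$ be ample on $Y$. Let
$$Z\subset\Def(Y,h)\times\Def(X)$$
be the germ of the locus where $\ch(\Theta)$ stays a Hodge class. The ambient space is open in a Hermitian symmetric domain of dimension $40$, and $H^\ast(Y\times X^n)$ is a homogeneous variation of Hodge structures on it. So $Z$ is the germ of an orbit of the stabiliser of $\ch(\Theta)$. In particular, it is smooth, and its tangent space is the kernel of contraction with $\ch(\Theta)$. Contraction factors through $\Ext^2(\Theta,\Theta)^{\Sn}\cong\CC^{23}$, see \cite{BF1}, and hence $\dim Z\geq17$.

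By Lemma \ref{lem:sr} and Proposition \ref{prop:sr}, the kernel $\Theta$ extends over $Z$. Full faithfulness and orthogonality to the $\ko_{X_z}(i)$ are open conditions. So, by Lemma \ref{lem:conn}, the $\Theta_z$ are equivalences onto $\ka_{X_z}^{[n]}$. By Lemma \ref{lem:sr},
\begin{equation}\label{eqn:top}
\Theta^H\bigl(H^{2n,0}(Y_z)\bigr)=H^{3,1}(X_z)^{\otimes n}.
\end{equation}
In particular, $Z\to\Def(Y,h)$ is injective.

Let $T\subset H^2(Y,\QQ)$ be the transcendental part at a very general point of $Z$. Its Hodge endomorphisms persist over $Z$. If they formed a field larger than $\QQ$, all periods would lie in one eigenspace, and then $\dim Z\leq10$. So by Zarhin's theorem \cite{Za}, the Hodge group of $T$ is ${\rm SO}(T)$. The stabiliser of $\ch(\Theta)$ contains the Hodge group of $H^2(Y_z)\oplus H^4(X_z)$, which surjects onto it. Hence $Z$ is identified with the germ of the period domain of $T$.

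The classes $B$ and $\delta/2$ define a homomorphism from the lattice $T_1\coloneqq T\cap H^2(Y,\ZZ)^\ast$ to $(\QQ/\ZZ)^2$. Its kernel contains a sublattice of rank two that is primitive in $T_1$. The orbit of this sublattice under a congruence subgroup of ${\rm SL}(T_1)$ is dense in the Grassmannian of real planes. So we find $z\in Z$ such that $Y_z$ has a rational period plane, and both $B$ and $\delta/2$ lie in $H^2(Y,\ZZ)+\NS(Y_z)_\QQ$. Then $\alpha_z$ is trivial, and $f$ lies in a hyperbolic plane of Hodge classes in $\Lambda_{Y_z,B}$. By (\ref{eqn:top}), the period of $X_z$ is defined over an imaginary quadratic field. So $\ka_{X_z}\cong\Db(S)$ for a K3 surface $S$ of Picard number $20$.

Thus $\Theta_z$ becomes an equivalence $K\colon\Db(Y_z)\to\Db(S^{[n]})$ with $\Theta^H=o^H\circ K^H$. By \S\,\ref{sec:LLV}\,(a), it induces an isometry
$$g\colon\Lambda_{Y,B}\to\wH(S,\ZZ)\oplus\ZZ\delta\cong\wH(\ka_X^{[n]},\ZZ),$$
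where the last identification is by parallel transport. We check that $g$ respects the Hodge structures at the origin of $Z$. Let $\sigma_Y$ and $\sigma_X$ be the periods there. The adjoint $(K^H)^{-1}\circ o^\dagger$ of $\Theta^H$ maps $\sigma_X^{\otimes n}$ into $H^{2n,0}(Y)=\ell(\sigma_Y)$. By Lemma \ref{lem:equiv}, the image spans $\ell(g^{-1}\sigma_X)$. Hence $g(\sigma_Y)\in\CC\sigma_X$.

It remains to show that $g$ is admissible. The algebraic part of $\Lambda_{S^{[n]}}$ is $U\oplus\NS(S^{[n]})$, and the second summand contains a hyperbolic plane. Tensoring with line bundles on $S^{[n]}$, and conjugating these functors by the Hilbert power of $T_\ko$, induces the Eichler transvections with respect to the two generators of $U$. These act trivially on the discriminant group. By Eichler's criterion \cite[Prop.\ 3.3]{GHS}, a product of them sends $g(f)$ to $f$. Now apply Lemma \ref{lem:adm}.
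\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
One implication is Proposition \ref{prop:nec}. Conversely, let $g\colon\Lambda_{Y,B}\to\wH(\ka_X^{[n]},\ZZ)$ be an admissible Hodge isometry, and write
\begin{equation}\label{eqn:gf}
g(f)=v+k\delta,\qquad v\in N_X,\quad(v)^2=k^2(2n-2).
\end{equation}
After reflecting in $\delta$, we may assume $k\geq0$. A prime dividing $v$ would divide $k(2n-2)$, and hence all products of $g(f)$ with integral classes. Since $f$ lies in a hyperbolic plane, $v$ is primitive.

Theorem \ref{thm:exist} gives a model $(Y',\alpha')$ and an admissible Hodge isometry $g'$ with $g'(f)=g(f)$. Then
$$g^{-1}g'=\exp(\lambda)\circ(\bar g\oplus\id_U),$$
where $\lambda\in\NS(Y)_\QQ$ and $\bar g\colon H^2(Y',\ZZ)\to H^2(Y,\ZZ)$ is an admissible Hodge isometry. Evaluating on $\exp(B'-\delta/2)e$ shows that $\lambda+\bar g(B')-B$ is integral, so $\bar g(\alpha')=\alpha$. By \cite[\S\,9]{Ma1}, one of $\pm\bar g$ is a parallel transport. The twisted D-equivalence theorem \cite{MSYZ}, in the form given in \cite[\S\,3.2]{Zh}, says that a parallel transport respecting Hodge structures and Brauer classes yields a derived equivalence. So $\Db(Y',\alpha')\cong\Db(Y,\alpha^{\pm1})$. By \S\,\ref{sec:powers}, the pair $(Y,\alpha)$ is a model in either case.\qed

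\subsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}
Assertion (i) follows from Theorem \ref{thm:exist}, Proposition \ref{prop:nec}, and (\ref{eqn:gf}).

For (ii), consider the classes $a\in\Lambda_{Y,B}^\ast$ that have order two in the discriminant group and satisfy $(a.f)=-1$. They are the classes
$$\exp(B-\delta/2)(e+\lambda+\delta/2+sf)\equiv e+B+\lambda\mod\QQ f$$
with $\lambda\in H^2(Y,\ZZ)$ and $s\in\ZZ$. So $\alpha$ is trivial if and only if one of them is of type $(1,1)$. By (\ref{eqn:gf}), this means that there exist $w\in N_X$ and an odd integer $j$ with
$$-1=\bigl(w+(j/2)\delta\,.\,v+k\delta\bigr)=(w.v)-jk(n-1).$$
This equation has a solution exactly when $d(v)$ and $k(n-1)$ are coprime. Indeed, if $d(v)$ is even then $j$ is automatically odd, and otherwise its parity can be changed by adding $d(v)$. As $(v)^2/2=k^2(n-1)$, this proves (ii).

For very general $X$ we have $N_X=A_2$. The values of $(v)^2/2=a^2-ab+b^2$ on primitive classes are exactly the numbers $q$ and $3q$ of Corollary \ref{cor}, with $d(v)=1$ and $d(v)=3$, respectively. The set of all these numbers and the set of all $q$ are both closed under taking divisors. This gives the first two assertions of the corollary. The last one follows because $Z_X$ is of ${\rm K3}^{[4]}$-type \cite{AL}.\qed

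\begin{remark}\label{rem:48}
For $X\in\kc_{48}$, the lattice $N_X$ contains $A_2\oplus\ZZ\tau$ with $(\tau)^2=-16$ as a primitive sublattice, and equality holds for the very general $X$. If $\lambda_1\in A_2$ is a root, then $v=4\lambda_1+\tau$ is primitive with $(v)^2=2^2\cdot4$. So $\ka_X^{[3]}$ has a model. On the other hand, the non-zero values of $a^2-ab+b^2$ have even $2$-adic valuation. Hence $a^2-ab+b^2-8c^2$ is anisotropic and does not represent $2$. Thus, for very general $X\in\kc_{48}$, neither $k=0$ nor $k=1$ is possible.
\end{remark}

\begin{thebibliography}{BLMNPS}
\bibitem[ADM]{ADM} N.\ Addington, W.\ Donovan, C.\ Meachan, \emph{Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences}, arXiv:1507.02597.
\bibitem[AL]{AL} N.\ Addington, M.\ Lehn, \emph{On the symplectic eightfold associated to a Pfaffian cubic fourfold}, J.\ Reine Angew.\ Math.\ 731 (2017).
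\bibitem[AT]{AT} N.\ Addington, R.\ Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math.\ J.\ 163 (2014).
\bibitem[AV]{AV} E.\ Amerik, M.\ Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, IMRN (2015).
\bibitem[BL]{BL} B.\ Bakker, C.\ Lehn, \emph{The global moduli theory of symplectic varieties}, arXiv:1812.09748.
\bibitem[BLM]{BLM} R.\ Bandiera, E.\ Lepri, M.\ Manetti, \emph{$L_\infty$ liftings of semiregularity maps via Chern--Simons classes}, Adv.\ Math.\ (2023).
\bibitem[BLMNPS]{BLMNPS} A.\ Bayer, M.\ Lahoz, E.\ Macr\`i, H.\ Nuer, A.\ Perry, P.\ Stellari, \emph{Stability conditions in families}, Publ.\ Math.\ IH\'ES 133 (2021).
\bibitem[Be]{Beck} T.\ Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, arXiv:2103.13382.
\bibitem[Bl]{Bl} J.\ Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc.\ Lecture Notes 50 (2010).
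\bibitem[BH]{BH} A.\ Bottini, D.\ Huybrechts, \emph{Derived categories of Fano varieties of lines}, arXiv:2501.03534.
\bibitem[BKR]{BKR} T.\ Bridgeland, A.\ King, M.\ Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J.\ Amer.\ Math.\ Soc.\ 14 (2001).
\bibitem[BF1]{BF1} R.-O.\ Buchweitz, H.\ Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos.\ Math.\ 137 (2003).
\bibitem[BF2]{BF2} R.-O.\ Buchweitz, H.\ Flenner, \emph{The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah--Chern character}, Adv.\ Math.\ 217 (2008).
\bibitem[FMK]{Ker} \emph{A Fourier--Mukai kernel for Kemboi--Segal}, arXiv:2612.39964.
\bibitem[GHS]{GHS} V.\ Gritsenko, K.\ Hulek, G.\ Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J.\ Algebra 322 (2009).
\bibitem[GZ]{GZ} H.\ Guo, R.\ Zhang, \emph{Derived Torelli for Kuznetsov components of cubic fourfolds}, arXiv:2611.01716.
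\bibitem[HS]{HS} M.\ Hartlieb, S.\ Shah, \emph{Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components}, arXiv:2603.11350.
\bibitem[Hu]{Huy} D.\ Huybrechts, \emph{The K3 category of a cubic fourfold}, arXiv:1505.01775.
\bibitem[HMS]{HMS} D.\ Huybrechts, E.\ Macr\`i, P.\ Stellari, \emph{Stability conditions for generic K3 categories}, Compos.\ Math.\ 144 (2008).
\bibitem[Ka]{Ka} Y.\ Kawamata, \emph{Equivalences of derived categories of sheaves on smooth stacks}, Amer.\ J.\ Math.\ 126 (2004).
\bibitem[KS]{KS} K.\ Kemboi, E.\ Segal, \emph{The Fano of lines, the Kuznetsov component, and a flop}, arXiv:2506.20559.
\bibitem[Ku]{Kuz} A.\ Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J.\ Reine Angew.\ Math.\ 753 (2019).
\bibitem[LB]{LB} L.\ Li Bassi, \emph{The categorical Hilbert square and the two double EPW sextics of a Gushel--Mukai fourfold}, arXiv:2612.00526.
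\bibitem[Ma1]{Ma1} E.\ Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc.\ Math.\ 8 (2011).
\bibitem[Ma2]{Ma2} E.\ Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, arXiv:1105.3223.
\bibitem[Ma3]{Ma3} E.\ Markman, \emph{Naturality of the hyperholomorphic sheaf over the cartesian square of a manifold of $K3^{[n]}$-type}, arXiv:1608.05798.
\bibitem[Ma4]{Ma4} E.\ Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos.\ Math.\ 160 (2024).
\bibitem[MM1]{MM1} E.\ Markman, S.\ Mehrotra, \emph{A global Torelli theorem for rigid hyperholomorphic sheaves}, arXiv:1310.5782.
\bibitem[MM2]{MM2} E.\ Markman, S.\ Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.
\bibitem[MMV]{MMV} E.\ Markman, S.\ Mehrotra, M.\ Verbitsky, \emph{Rigid hyperholomorphic sheaves remain rigid along twistor deformations of the underlying hyperk\"ahler manifold}, arXiv:1706.09348.
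\bibitem[MSYZ]{MSYZ} D.\ Maulik, J.\ Shen, Q.\ Yin, R.\ Zhang, \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2408.14775.
\bibitem[Ni]{Nik} V.\ Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math.\ USSR Izv.\ 14 (1980).
\bibitem[Pe]{Pe} A.\ Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem[Pr]{Pr} J.\ Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math.\ Sigma 12 (2024).
\bibitem[Ta]{Ta} L.\ Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom.\ Topol.\ 27 (2023).
\bibitem[Ve]{Ve} M.\ Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math.\ 215 (2015). Erratum, arXiv:1708.05802.
\bibitem[Za]{Za} Yu.\ Zarhin, \emph{Hodge groups of K3 surfaces}, J.\ Reine Angew.\ Math.\ 341 (1983).
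\bibitem[Zh]{Zh} R.\ Zhang, \emph{A twisted derived category of hyper-K\"ahler varieties of $K3^{[n]}$-type}, arXiv:2502.02143.
\end{thebibliography}

\end{document}
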